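\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ot}{\otimes}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mff}{\mathfrak{f}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfs}{\mathfrak{s}}
\newcommand{\mfz}{\mathfrak{z}}
\newcommand{\mfsl}{\mathfrak{sl}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\mbF}{\mathbf{F}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\ad}{ad}
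\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\title{The classification of irreducible rational $R$-matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the irreducible solutions $R(u)=1+O(u^{-1})$ of the quantum Yang--Baxter equation on a complex vector space of any finite dimension. No symmetry, unitarity, regularity or convergence is assumed. We prove that, up to a scalar factor, every such solution is a tensor product of $R$-matrices of irreducible representations of Yangians of simple Lie algebras. The solutions are therefore parametrized by Dynkin diagrams, coupling constants and Drinfeld polynomials. This is deduced from analogues of the theorems of Levi and Lie, which also describe all reducible solutions up to degeneration. We then show that, when the value at infinity is allowed to be any even symmetry, every irreducible solution is a twist of one built from Yangian $R$-matrices.
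\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Yangian $Y(\mfg)$ of a simple Lie algebra $\mfg$ was introduced by Drinfeld \cite{Dr1} as a tool for solving the quantum Yang--Baxter equation
\begin{equation}\label{QYBE}
R_{12}(u)R_{13}(u+v)R_{23}(v)=R_{23}(v)R_{13}(u+v)R_{12}(u).
\end{equation}
Each finite-dimensional representation $\rho:Y(\mfg)\to\End V$ gives a solution $R_\rho(u)$ in $1+u^{-1}\End(V\ot V)[\![u^{-1}]\!]$, and this solution is rational up to a scalar factor when $\rho$ is irreducible. The Yangian can in turn be recovered from $R_\rho(u)$, for any non-trivial $\rho$, by means of the $RTT$-relation. This was stated in \cite{Dr1} for irreducible $\rho$ and proven in general by Wendlandt \cite{W}.

Both constructions begin with a simple Lie algebra, whereas \eqref{QYBE} does not mention one. It is thus natural to ask whether Yangians account for all solutions of this form. It is often said that they do (see for instance \cite{Lo}), and Drinfeld did state a converse to his construction in \cite[Theorem 5]{Dr1}. In that converse, however, a simple Lie algebra acting on $V$ is given in advance, and the coefficient of $u^{-1}$ is assumed to be its Casimir tensor. A simple Lie algebra is also part of the data in the Belavin--Drinfeld classification of classical $r$-matrices \cite{BD}. Without a symmetry assumption, classifications have been carried out in small dimensions, notably for $\dim V=2$: see \cite{Kr,dLP} and the references therein. To our knowledge, it has not been decided whether larger spaces carry irreducible solutions $R(u)=1+O(u^{-1})$ which are unrelated to simple Lie algebras.

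The first goal of this paper is to prove that they do not. Call a solution \emph{irreducible} if there is no subspace $0\neq U\subsetneq V$ for which it preserves both $U\ot V$ and $V\ot U$. Some condition of this kind is necessary, since every diagonal matrix of series solves \eqref{QYBE}. We prove in Theorem \ref{T:main} that \emph{every irreducible solution in $1+u^{-1}\End(V\ot V)[\![u^{-1}]\!]$ has the form}
\begin{equation*}
R(u)=f(u)\,R_{\rho_1}(u)\ot\cdots\ot R_{\rho_m}(u),\qquad V=V_1\ot\cdots\ot V_m,
\end{equation*}
\emph{where $f(u)$ is a scalar series and $\rho_i$ is an irreducible representation on $V_i$ of the Yangian of a simple Lie algebra $\mfg_i$.} The Lie algebras and their invariant forms are determined by $R(u)$, and so are the $\rho_i$, up to shifts. The Cartan--Killing list and Drinfeld's polynomials \cite{Dr2} therefore give a complete list of the irreducible solutions. In particular, all of them are rational and unitary up to a scalar factor. By \cite{W}, it also follows that the $RTT$-algebra of any irreducible solution which is not a tensor product is a Yangian tensored with a polynomial algebra: see Corollary \ref{C:RTT}.

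Our second goal is a structure theory for arbitrary solutions, from which the classification will follow. Write $R(u)=1-ru^{-1}+\cdots$, and call $R(u)$ \emph{solvable} if $[r_{12},r_{13}]$ is nilpotent. In Section \ref{Sec:Levi} we prove an analogue of Levi's theorem: every solution is the product of a Yangian $R$-matrix and a solvable solution which commutes with the Yangian in each tensor factor (Theorem \ref{T:Levi}). In Section \ref{Sec:Lie} we prove an analogue of Lie's theorem: a solvable solution which is completely reducible is diagonal (Theorem \ref{T:Lie}). Together these results describe all completely reducible solutions, and hence all solutions up to degeneration: see Theorem \ref{T:cr} and Corollary \ref{C:deg}.

The main difficulty lies in the second of these theorems. The tensor $r$ is an invariant of the Lie algebra $\mfs$ of symmetries of $R(u)$, but many Lie algebras other than the reductive ones have invariant tensors. Irreducibility involves all the coefficients of $R(u)$, so it does not tell us that $\mfs$ acts semisimply, or even that $r\neq0$. We get around this by studying the closure of the conjugacy class of $R(u)$. If the closure contains $1$, we show that all the coefficients preserve Kempf's optimal destabilizing filtration of $V$ (Proposition \ref{P:null}). If it does not, we pass to the closed conjugacy class in the closure, where the symmetry algebra is reductive. There we find a decomposition of $V$, and we prove that it lifts to $R(u)$ (Propositions \ref{P:closed} and \ref{P:lift}).

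In Section \ref{Sec:twist} we relax the condition $R(\infty)=1$. Theorem \ref{T:twist} shows that an irreducible solution whose value at infinity is an even symmetry, in the sense of Gurevich \cite{Gu}, is a twist of one of the solutions of Theorem \ref{T:cr}. Solutions associated with Lie superalgebras and solutions which are unbounded at infinity are not classified here.

We close with some remarks on the origin of the methods. The extraction of a Lie algebra from the first coefficient of an $R$-matrix is familiar from the work of Maulik and Okounkov \cite{MO}. The arguments of Section \ref{Sec:Levi} include a proof of Drinfeld's converse, and the idea of verifying a relation of the Yangian by showing that it is a primitive element appears in the proof of \cite[Theorem 2.6]{GRW}. Instability theory has been applied to Lie brackets by Lauret \cite{La}. The use of Deligne's theorem in Section \ref{Sec:twist} follows Etingof and Gelaki \cite{EG}.

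\section{Preliminaries}\label{Sec:Pre}

\subsection{Solutions and their legs}
All vector spaces are over $\C$, and $V$ denotes a nonzero finite-dimensional vector space. For $x\in\End V$ we write $x_1=x\ot1$ and $x_2=1\ot x$. The \emph{first legs} of $B\in\End V\ot\End V$ are the elements $(1\ot\phi)B$ with $\phi\in(\End V)^*$, and its \emph{second legs} are the elements $(\phi\ot1)B$. The legs of a series are the legs of its coefficients.

If $R(u)\in\End(V\ot V)[\![u^{-1}]\!]$, then each side of \eqref{QYBE} is a formal sum, over $n\geq0$, of homogeneous rational functions of degree $-n$ in $u$ and $v$. The equation means that these agree for every $n$. Equivalently, it holds in $\End(V^{\ot3})(\!(u^{-1})\!)[\![v^{-1}]\!]$ once $(u+v)^{-1}$ has been expanded in powers of $v^{-1}$. This is the expansion we use when comparing coefficients of $v$.

\begin{definition}
A \emph{solution} on $V$ is a series $R(u)=1+\sum_{k\geq1}R^{(k)}u^{-k}$ with coefficients in $\End(V\ot V)$ which satisfies \eqref{QYBE}. We write $A(R)$ for the unital subalgebra of $\End V$ generated by its first and second legs. The solution is \emph{irreducible} (resp.\ \emph{completely reducible}) if $V$ is an irreducible (resp.\ completely reducible) $A(R)$-module.
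\end{definition}

A subspace $U$ is $A(R)$-stable exactly when $R(u)$ preserves $U\ot V$ and $V\ot U$, so this agrees with the terminology of the introduction.

If $R(u)$ is a solution, then so is $R_{21}(u)$, as one sees by exchanging the first and third tensor factors in \eqref{QYBE}. Solutions on $V$ and $V'$ have a tensor product, which is a solution on $V\ot V'$. If $V=\bigoplus_aV_a$ is a decomposition into $A(R)$-submodules, then $R(u)$ is the direct sum of its \emph{blocks} $R^{ab}(u)$, which act on the spaces $V_a\ot V_b$. Multiplying each block by its own series $f_{ab}(u)\in1+u^{-1}\C[\![u^{-1}]\!]$ produces another solution, and does not change the set of stable subspaces of any $V_a$.

Two solutions are \emph{equivalent} if they differ by an isomorphism of the underlying spaces and a scalar factor in $1+u^{-1}\C[\![u^{-1}]\!]$. A solution is \emph{diagonal} if $A(R)$ consists of diagonal matrices in some basis of $V$.

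\subsection{Yangians}\label{ssec:Y}
Let $\mfg$ be a simple Lie algebra with a non-degenerate invariant form $(\cdot,\cdot)$, and let $\Omega\in\mfg\ot\mfg$ be the Casimir tensor of this form. Let $\mff=\bigoplus_{n\geq1}\mff_n$ be the free Lie algebra on a copy $J(\mfg)$ of the adjoint representation, and set
\begin{equation*}
\wt Y(\mfg)=U(\mfg\ltimes\mff).
\end{equation*}
This algebra is graded by $\deg X=0$ and $\deg J(X)=1$, and we write $\mbF_n$ for the sum of its components of degree at most $n$. It has a coproduct $\Delta$ and automorphisms $\tau_s$, for $s\in\C$, given by
\begin{gather*}
\Delta(X)=X_1+X_2,\qquad \Delta(J(X))=J(X)_1+J(X)_2+\tfrac12[X_1,\Omega],\\
\tau_s(X)=X,\qquad\tau_s(J(X))=J(X)+sX.
\end{gather*}
The Yangian is a quotient $\pi:\wt Y(\mfg)\to Y(\mfg)$ to which $\Delta$ and $\tau_s$ descend. The next theorem collects the properties which we shall need. They are due to Drinfeld \cite{Dr1}, and we follow the conventions of \cite[Section 3]{W}. See also \cite{GRW,GTLW} for proofs.

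\begin{theorem}\label{T:Y}
Set $d=3$ if $\mfg\cong\mfsl_2$, and $d=2$ otherwise.
\begin{enumerate}
\item\label{Y:1} The ideal $\Ker\pi$ is generated by elements of $\mff_d+\mbF_{d-1}$.
\item\label{Y:2} There is an isomorphism $\gr Y(\mfg)\cong U(\mfg[z])$ under which $X$ and $J(X)$ correspond to $X$ and $Xz$.
\item\label{Y:3} Let $\mcR(u)$ be the universal $R$-matrix, and let $\rho:Y(\mfg)\to\End V$ be a representation. Then $R_\rho(u)=(\rho\ot\rho)\mcR(-u)$ is a solution. Suppressing $\rho$ from the notation, we have
\begin{gather}
R_\rho(u)=1-\Omega u^{-1}+\left((J\ot1-1\ot J)(\Omega)+\tfrac12\Omega^2\right)u^{-2}+O(u^{-3}),\label{R-exp}\\
(\tau_u\ot1)\Delta(a)\cdot R_\rho(u)=R_\rho(u)\cdot(\tau_u\ot1)\Delta^{\mathrm{op}}(a)\quad\text{for all }a\in Y(\mfg).\label{inter}
\end{gather}
\item\label{Y:4} We have $R_{\rho\circ\tau_s}(u)=R_\rho(u)$ and $R_\rho(u)R_\rho(-u)_{21}=1$. If $\rho$ is irreducible, then $R_\rho(u)$ is a scalar series times the expansion of a rational function.
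\end{enumerate}
\end{theorem}

Now let $\mfg=\mfg_1\oplus\cdots\oplus\mfg_m$ be semisimple, where $m=0$ is allowed, and fix a non-degenerate invariant form on each simple ideal. We set $Y(\mfg)=Y(\mfg_1)\ot\cdots\ot Y(\mfg_m)$. For a representation $\rho$ of $Y(\mfg)$, we define $R_\rho(u)$ to be the product of the commuting solutions attached to its restrictions to the $Y(\mfg_i)$. Then \eqref{R-exp} and \eqref{inter} continue to hold, with $\Omega$ the Casimir tensor of $\mfg$.

\begin{lemma}\label{L:legs}
If $\rho$ is injective on $\mfg$, then $A(R_\rho)=\rho(Y(\mfg))$.
\end{lemma}
\begin{proof}
We argue as in \cite[Lemma 6.1]{W}. Clearly $A(R_\rho)\subset\rho(Y(\mfg))$. Each $X\in\mfg$ is equal to $(1\ot\phi)\Omega$ for some $\phi\in(\End V)^*$, so $\mfg\subset A(R_\rho)$. Applying $1\ot\phi$ to the coefficient of $u^{-2}$ in \eqref{R-exp} gives $J(X)$ modulo $\rho(U(\mfg))$.
\end{proof}

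\subsection{Orbit closures}
Let $G$ be a connected reductive group and $W$ a finite-dimensional rational $G$-module. A cocharacter $\lambda:\C^\times\to G$ defines a grading on $W$ and on $\Lie G$. We write $w^{[n]}$ for the component of $w$ on which $\lambda(t)$ acts by $t^n$.

\begin{theorem}\label{T:GIT}
Let $w\in W$.
\begin{enumerate}
\item\label{G:1} There is a cocharacter $\lambda$ such that $\lim_{t\to0}\lambda(t)w$ exists and has a closed orbit.
\item\label{G:2} If the orbit of $w$ is closed, then the stabilizer of $w$ is reductive.
\item\label{G:3} Suppose that $w\neq0$ and $0\in\overline{Gw}$. Then there are a cocharacter $\lambda$ and an integer $e>0$ such that $w=\sum_{n\geq e}w^{[n]}$, and such that no nonzero element of $\Lie G$ of negative degree annihilates $w^{[e]}$.
\end{enumerate}
\end{theorem}

Part \eqref{G:1} is the Hilbert--Mumford criterion in the form \cite[Theorem 1.4]{Ke}, and Part \eqref{G:2} is Matsushima's theorem \cite{Ma}. In Part \eqref{G:3} one takes for $\lambda$ an optimal cocharacter of $w$ in the sense of Kempf, and for $w^{[e]}$ the lowest nonzero component. Then $\lambda$ is also optimal for $w^{[e]}$, by \cite[Proposition 1.9]{RR} (see also \cite[Section 9]{Ne}). By \cite[Theorem 3.4 and Corollary 3.5]{Ke}, the stabilizer of $w^{[e]}$ therefore lies in the parabolic subgroup defined by $\lambda$, whose Lie algebra is the non-negative part of $\Lie G$.

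\section{The symmetry algebra of a solution}\label{Sec:sym}

In this section we read off the information contained in the first two non-trivial terms of \eqref{QYBE} at $v=\infty$. The \emph{symmetry algebra} of a solution $R(u)$ is the Lie algebra
\begin{equation*}
\mfs=\mfs(R)=\{x\in\End V\,:\,[x_1+x_2,R(u)]=0\}.
\end{equation*}
We call a series $B(u)\in\End(V\ot V)[\![u^{-1}]\!]$ an \emph{intertwiner} for $R(u)$ if
\begin{equation}\label{BRR}
B_{12}(u)R_{13}(u+v)R_{23}(v)=R_{23}(v)R_{13}(u+v)B_{12}(u).
\end{equation}
In particular, $R(u)$ is itself an intertwiner.

\begin{lemma}\label{L:exp}
Let $R(u)=1-cu^{-k}+c'u^{-k-1}+\cdots$ be a solution, where $k\geq1$. Set $\epsilon=\delta_{k,1}$ and $K=k^{-1}(c'-\frac\epsilon2c^2)$.
\begin{enumerate}
\item\label{E:1} The tensor $c$ is an $\mfs$-invariant element of $\mfs\ot\mfs$.
\item\label{E:2} Let $\phi\in(\End V)^*$, and set $X=(1\ot\phi)c$ and $J=(1\ot\phi)K$. Then every intertwiner $B(u)$ commutes with $X_1+X_2$ and satisfies
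\begin{equation}\label{JB}
\left(uX_1+J_1+J_2+\tfrac\epsilon2[X_1,c_{21}]\right)B(u)=B(u)\left(uX_1+J_1+J_2-\tfrac\epsilon2[X_1,c_{21}]\right).
\end{equation}
\item\label{E:3} If $k\geq2$, then $[c_{12},c_{13}]=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The coefficient of $v^{-k}$ in \eqref{BRR} gives
\begin{equation}\label{Bc}
[B_{12}(u),c_{13}+c_{23}]=0.
\end{equation}
Hence $B(u)$ commutes with $X_1+X_2$. Taking $B=R$, we find that the first legs of $c$ lie in $\mfs$. The same is true of its second legs, because $R_{21}(u)$ is a solution with the same symmetry algebra. As $-c$ is a coefficient of $R(u)$, it is $\mfs$-invariant. This proves \eqref{E:1}.

The coefficient of $v^{-k-1}$ in \eqref{BRR} gives
\begin{equation*}
B_{12}(u)\left(kuc_{13}+c'_{13}+c'_{23}+\epsilon c_{13}c_{23}\right)=\left(kuc_{13}+c'_{13}+c'_{23}+\epsilon c_{23}c_{13}\right)B_{12}(u).
\end{equation*}
By \eqref{Bc}, we may subtract $\frac\epsilon2(c_{13}+c_{23})^2$ inside both pairs of parentheses. After dividing by $k$, we obtain
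\begin{equation*}
B_{12}(u)\left(uc_{13}+K_{13}+K_{23}+\tfrac\epsilon2[c_{13},c_{23}]\right)=\left(uc_{13}+K_{13}+K_{23}-\tfrac\epsilon2[c_{13},c_{23}]\right)B_{12}(u).
\end{equation*}
Part \eqref{E:1} implies that $[c_{13},c_{23}]=-[c_{13},c_{21}]$. Making this substitution and applying $\phi$ to the third tensor factor yields \eqref{JB}.

If $k\geq2$, then the coefficient of $u^{1-k}$ in \eqref{JB}, with $B=R$, gives $[X_1,c]=0$. This holds for every first leg $X$ of $c$, which proves \eqref{E:3}.
\end{proof}

We shall make repeated use of the following consequence of Schur's lemma. If $\mathfrak a=\mfz\oplus\bigoplus_i\mfg_i$ is a reductive Lie algebra with center $\mfz$ and simple ideals $\mfg_i$, then
\begin{equation}\label{invariants}
(\mathfrak a\ot\mathfrak a)^{\mathfrak a}=(\mfz\ot\mfz)\oplus\bigoplus_i\C\,\Omega^i,
\end{equation}
where $\Omega^i$ is the Casimir tensor of the Killing form of $\mfg_i$.

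\begin{definition}
A solution $R(u)=1-ru^{-1}+O(u^{-2})$ is \emph{solvable} if $[r_{12},r_{13}]$ is a nilpotent endomorphism of $V^{\ot3}$.
\end{definition}

\begin{lemma}\label{L:ideal}
Suppose that $R(u)=1-ru^{-1}+O(u^{-2})$ is a solution which is not solvable. Then there is a decomposition $\mfs=\mfg\oplus\mfs'$ into ideals, with $\mfg$ simple, such that $r=\Omega+r'$. Here $r'\in\mfs'\ot\mfs'$, and $\Omega$ is the Casimir tensor of a non-degenerate invariant form on $\mfg$.
\end{lemma}
\begin{proof}
Choose a composition series of the $\mfs$-module $V$. The image $\bar\mfs$ of $\mfs$ in $\End(\gr V)$ has a faithful completely reducible representation, and is therefore reductive. By Lemma \ref{L:exp}, $r$ has an image $\bar r\in(\bar\mfs\ot\bar\mfs)^{\bar\mfs}$. If the legs of $\bar r$ were central, then $[r_{12},r_{13}]$ would act as zero on $\gr(V^{\ot3})$ and would be nilpotent. By \eqref{invariants}, there is thus a surjection $p:\mfs\to\bar\mfg$ onto a simple Lie algebra such that $(p\ot p)r$ is a non-degenerate invariant tensor.

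The map $\bar\mfg^*\to\mfs$ given by $\psi\mapsto(1\ot\psi p)r$ is a homomorphism of $\mfs$-modules, and its composition with $p$ is bijective. Its image $\mfg$ is therefore an ideal complementary to $\mfs'=\Ker p$. Since $r$ is $\mfg$-invariant, it has no component in $\mfg\ot\mfs'$ or $\mfs'\ot\mfg$, and the lemma follows.
\end{proof}

\section{The Levi decomposition of a solution}\label{Sec:Levi}

We now show that the simple ideal provided by Lemma \ref{L:ideal} gives rise to an action of its Yangian, and that the corresponding $R$-matrix splits off as a factor of $R(u)$.

\subsection{The action of the Yangian}

\begin{proposition}\label{P:action}
In the setting of Lemma \ref{L:ideal}, the inclusion $\mfg\subset\End V$ extends to a homomorphism $\rho:Y(\mfg)\to A(R)$ such that \eqref{inter} holds with $R(u)$ in place of $R_\rho(u)$.
\end{proposition}
\begin{proof}
\textit{Step 1}: The statement holds with $\wt Y(\mfg)$ in place of $Y(\mfg)$.

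We apply Lemma \ref{L:exp} with $k=1$ and $c=r$. The maps $\phi\mapsto(1\ot\phi)r$ and $\phi\mapsto(1\ot\phi)K$ are homomorphisms of $\mfg$-modules $(\End V)^*\to\End V$, because $r$ and $K$ are $\mfg$-invariant. They take values in $A(R)$, and the image of the first contains $\mfg$. By complete reducibility there is a $\mfg$-module map $X\mapsto\phi_X$ such that $(1\ot\phi_X)r=X$ for all $X\in\mfg$. The formulas
\begin{equation*}
\rho(X)=X,\qquad\rho(J(X))=(1\ot\phi_X)K
\end{equation*}
then define a homomorphism $\rho:\wt Y(\mfg)\to A(R)$. As $[X_1,r_{21}]=[X_1,\Omega]$ for $X\in\mfg$, Part \eqref{E:2} of Lemma \ref{L:exp} says that
\begin{equation}\label{inter2}
(\rho\tau_u\ot\rho)\Delta(a)\cdot R(u)=R(u)\cdot(\rho\tau_u\ot\rho)\Delta^{\mathrm{op}}(a)
\end{equation}
for $a=X$ and $a=J(X)$. Hence \eqref{inter2} holds for all $a\in\wt Y(\mfg)$.

Set $M=\Ker\pi\cap(\mff_d+\mbF_{d-1})$. By Part \eqref{Y:1} of Theorem \ref{T:Y}, it remains to prove that $\rho(M)=0$.

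\smallskip
\noindent\textit{Step 2}: We have $\rho(M)\subset\mfs$.

The natural map $\mff_n\to\mfg z^n$ is bijective for $1\leq n<d$. By Part \eqref{Y:2} of Theorem \ref{T:Y}, $\pi$ is therefore injective on $\mbF_{d-1}$. Let $a\in M$. Its component of degree $d$ lies in $\mff$. Since $\Delta$ agrees with the standard coproduct of $U(\mfg\ltimes\mff)$ up to terms of lower degree, and $\tau_s$ agrees with the identity up to such terms, we have
\begin{equation*}
\Delta(a)-a\ot1-1\ot a\in\mbF_{d-1}\ot\mbF_{d-1}\quad\text{ and }\quad\tau_s(a)-a\in\mbF_{d-1}.
\end{equation*}
These two elements are annihilated by $\pi\ot\pi$ and $\pi$, respectively, so both vanish. For this $a$, the relation \eqref{inter2} thus reads $[\rho(a)_1+\rho(a)_2,R(u)]=0$.

\smallskip
\noindent\textit{Step 3}: We have $\rho(M)=0$.

The restriction $\rho:M\to\mfs$ is a homomorphism of $\mfg$-modules, and every irreducible constituent of $\mfs=\mfg\oplus\mfs'$ is adjoint or trivial. Taking components of degree $d$ embeds $M$ into $N=\Ker(\mff_d\to\mfg z^d)$. It is enough to check that $N$ has no adjoint or trivial constituent.

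If $\mfg\cong\mfsl_2$, then $\mff_3\cong(\mfg\ot\Lambda^2\mfg)/\Lambda^3\mfg$ is the sum of the irreducible modules of dimensions $3$ and $5$, and $N$ is the second of these. Otherwise, $N$ is the kernel of the bracket $\Lambda^2\mfg\to\mfg$. The Jacobi identity gives
\begin{equation*}
\big(\Omega\cdot(x\ot y-y\ot x),\,x'\ot y'\big)=([x,x'],[y,y'])-([x,y'],[y,x'])=([x,y],[x',y']),
\end{equation*}
so $\Omega$ acts as zero on $N$. The quadratic Casimir element of $U(\mfg)$ therefore acts on $N$ by twice its eigenvalue on $\mfg$, which excludes both adjoint and trivial constituents.
\end{proof}

\subsection{The factorization}

\begin{lemma}\label{L:commutant}
Let $V$ be a $Y(\mfg)$-module and set $\mcE=\End_{Y(\mfg)}V$. If $C(u)\in\End(V\ot V)[\![u^{-1}]\!]$ commutes with $(\tau_u\ot1)\Delta^{\mathrm{op}}(a)$ for all $a\in Y(\mfg)$, then its coefficients lie in $\mcE\ot\mcE$.
\end{lemma}
\begin{proof}
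Write $C(u)=\sum_{n\geq0}C^{(n)}u^{-n}$. For each $X\in\mfg$, this series commutes with $X_1+X_2$ and with $uX_1+J(X)_1+J(X)_2-\frac12[X_1,\Omega]$. The coefficient of $u$ in the second commutator shows that $C^{(0)}$ commutes with $X_1$. It then commutes with $X_2$ as well, so $C^{(0)}\in(\End_\mfg V)^{\ot2}$. The constant term of the same commutator now gives
\begin{equation}\label{C0}
[X_1,C^{(1)}]+[J(X)_1,C^{(0)}]+[J(X)_2,C^{(0)}]=0.
\end{equation}
Let $p:\End V\to\End_\mfg V$ be the $\mfg$-equivariant projection. It is a homomorphism of $\End_\mfg V$-bimodules, and it annihilates $J(X)$ and $[X,\End V]$. Applying $p\ot1$ to \eqref{C0}, we obtain $[J(X)_2,C^{(0)}]=0$. Since $[X_1,C^{(1)}]=-[X_2,C^{(1)}]$, applying $1\ot p$ instead gives $[J(X)_1,C^{(0)}]=0$. Thus $C^{(0)}\in\mcE\ot\mcE$. The series $u(C(u)-C^{(0)})$ again satisfies the hypothesis, and the lemma follows by induction.
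\end{proof}

We can now prove our analogue of Levi's theorem.

\begin{theorem}\label{T:Levi}
Let $R(u)$ be any solution on $V$. Then there exist a semisimple Lie subalgebra $\mfg\subset\End V$ with a non-degenerate invariant form, a homomorphism $\rho:Y(\mfg)\to A(R)$ extending the inclusion of $\mfg$, and a solvable solution $C(u)$ such that
\begin{equation*}
R(u)=R_\rho(u)\,C(u)\quad\text{ and }\quad A(C)\subset A(R)\cap\End_{Y(\mfg)}V.
\end{equation*}
\end{theorem}
\begin{proof}
We use induction on the rank of the tensor $r=-R^{(1)}$. If $R(u)$ is solvable, and in particular if $r=0$, we take $\mfg=0$.

Otherwise, let $\mfg$ and $\rho$ be as in Proposition \ref{P:action}, and set $C(u)=R_\rho(u)^{-1}R(u)$. Its legs lie in $A(R)$. Both $R(u)$ and $R_\rho(u)$ satisfy \eqref{inter}, so by Lemma \ref{L:commutant} the legs of $C(u)$ commute with $\rho(Y(\mfg))$. Each side of \eqref{QYBE} for $R(u)$ is therefore the product of the corresponding sides for $R_\rho(u)$ and for $C(u)$. It follows that $C(u)$ is a solution.

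We have $C^{(1)}=-r'$, whose rank is smaller than that of $r=\Omega+r'$. By induction, $C(u)=R_{\rho'}(u)C'(u)$ for suitable $\mfg'$, $\rho'$ and $C'(u)$. The algebras $\rho'(Y(\mfg'))$ and $A(C')$ lie in $A(C)$, and so commute with $\rho(Y(\mfg))$. Hence $\rho$ and $\rho'$ define a representation of $Y(\mfg\oplus\mfg')$ which, together with $C'(u)$, has the required properties.
\end{proof}

\section{Solvable solutions}\label{Sec:Lie}

The goal of this section is to prove that a completely reducible solvable solution is diagonal. We fix a decomposition $V=\bigoplus_aV_a$, set
\begin{equation*}
G=\prod_aGL(V_a),
\end{equation*}
and consider only solutions for which each $V_a$ is stable. Their legs lie in $\Lie G$.

The group $G$ acts on such solutions, an element $g$ acting through conjugation by $g\ot g$. The matrix entries of $R(u)-1$ span a finite-dimensional subspace $F\subset u^{-1}\C[\![u^{-1}]\!]$. The orbit of $R(u)-1$ thus lies in the finite-dimensional $G$-module $\Lie G\ot\Lie G\ot F$, and Theorem \ref{T:GIT} applies to it. The equation \eqref{QYBE} and solvability are closed conditions. Every point of $\overline{G\cdot R}$ is therefore a solution, and it is solvable if $R(u)$ is.

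\subsection{Solutions which degenerate to the identity}

\begin{proposition}\label{P:null}
Suppose that $R(u)\neq1$ and $1\in\overline{G\cdot R}$. Then at least one $V_a$ is a reducible $A(R)$-module.
\end{proposition}
\begin{proof}
Apply Part \eqref{G:3} of Theorem \ref{T:GIT} to $w(u)=R(u)-1$, and let $\lambda$ and $e$ be as in that statement. Let $\mfp$ be the non-negative part of $\Lie G$. It is a unital associative subalgebra of $\End V$.

\smallskip
\noindent\textit{Step 1}: Every leg of $R(u)$ lies in $\mfp$.

Suppose that some $R^{(k)}$ has a first leg $y=(1\ot\phi)R^{(k)}$ which does not lie in $\mfp$, and take $k$ minimal with this property. The coefficient of $v^{-k}$ in $R_{13}(u+v)R_{23}(v)$ is the sum of $R^{(k)}_{13}+R^{(k)}_{23}$ and a $\C[u]$-linear combination of products $R^{(i)}_{13}R^{(j)}_{23}$ with $0\leq i,j<k$, where $R^{(0)}=1$. The coefficient of $v^{-k}$ in $R_{23}(v)R_{13}(u+v)$ has the same form, with the products reversed. Taking the coefficient of $v^{-k}$ in \eqref{QYBE} and applying $\phi$ to the third tensor factor, we obtain
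\begin{equation*}
R(u)\big(y_1+y_2+q(u)\big)=\big(y_1+y_2+q'(u)\big)R(u).
\end{equation*}
By the minimality of $k$, here $q(u)$ and $q'(u)$ are polynomials in $u$ with coefficients in $\mfp\ot\mfp$. We rewrite this relation as
\begin{equation}\label{key}
[y_1+y_2,w(u)]=\big(q(u)-q'(u)\big)+\big(w(u)q(u)-q'(u)w(u)\big).
\end{equation}
The left-hand side involves only negative powers of $u$, and $q(u)-q'(u)$ involves none. Every coefficient of the left-hand side is consequently a coefficient of $w(u)q(u)-q'(u)w(u)$, and so has no component of $\lambda$-degree less than $e$.

Let $x=y^{[-n]}$ be the lowest nonzero component of $y$, so that $n>0$. The component of degree $e-n$ of the left-hand side of \eqref{key} is $[x_1+x_2,w^{[e]}(u)]$, and we have just seen that it vanishes. This contradicts the choice of $\lambda$. Hence all first legs lie in $\mfp$. The conclusion of Part \eqref{G:3} of Theorem \ref{T:GIT} also holds for $w_{21}(u)$, with the same $\lambda$ and $e$, so the argument applies to the second legs as well.

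\smallskip
\noindent\textit{Step 2}: Some $V_a$ is reducible.

By Step 1, the subspaces $\bigoplus_{m\geq n}V_a^{[m]}$ are $A(R)$-stable. If every $V_a$ were irreducible, then $\lambda(t)$ would act by a scalar on each of them, and would therefore fix $w(u)$. This is impossible, since $w(u)\neq0$ and $e>0$.
\end{proof}

\subsection{Solutions with a closed orbit}

\begin{proposition}\label{P:closed}
Let $R(u)=1-cu^{-k}+\cdots$ be a solvable solution whose $G$-orbit is closed, and let $x$ be a first leg of $c$. Then $x$ is diagonalizable and lies in the center of $\mfs(R)\cap\Lie G$. Moreover, both $x_1$ and $x_2$ commute with every intertwiner for $R(u)$.
\end{proposition}
\begin{proof}
The Lie algebra $\mathfrak a=\mfs(R)\cap\Lie G$ is that of the stabilizer of $R(u)$, which is a reductive group by Part \eqref{G:2} of Theorem \ref{T:GIT}. Hence $\mathfrak a=\mfz\oplus\bigoplus_i\mfg_i$ is reductive and its center $\mfz$ consists of diagonalizable endomorphisms. By Lemma \ref{L:exp} and \eqref{invariants}, we have $c=c_\mfz+\sum_it_i\Omega^i$ with $c_\mfz\in\mfz\ot\mfz$ and $t_i\in\C$. Therefore
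\begin{equation}\label{cc}
[c_{12},c_{13}]=\sum_it_i^2\,[\Omega^i_{12},\Omega^i_{13}].
\end{equation}
The left-hand side is nilpotent. This holds by solvability if $k=1$, and by Part \eqref{E:3} of Lemma \ref{L:exp} if $k\geq2$. Choose a Hermitian inner product on $V$ which is invariant under a compact form of $\bigoplus_i\mfg_i$. Each $\Omega^i$ is then self-adjoint, so the operators $[\Omega^i_{12},\Omega^i_{13}]$ are skew-adjoint. They commute with each other, and hence the right-hand side of \eqref{cc} is diagonalizable. Both sides must thus vanish. Since $[\Omega^i_{12},\Omega^i_{13}]$ is a nonzero element of $\mfg_i^{\ot3}$, every $t_i$ is zero. This shows that $c\in\mfz\ot\mfz$, and proves the first assertion.

Write $x=(1\ot\phi)c$. The tensors $c$ and $K$ of Lemma \ref{L:exp} commute with $x_1+x_2$. We may therefore replace $\phi$ by its component of weight zero for $\ad x$, and then $J=(1\ot\phi)K$ commutes with $x$. Let $B(u)$ be an intertwiner. As $[x_1,c_{21}]=0$, the relation \eqref{JB} becomes
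\begin{equation*}
[ux_1+J_1+J_2,B(u)]=0.
\end{equation*}
Decompose $B(u)=\sum_\mu B_\mu(u)$, where $[x_1,B_\mu(u)]=\mu B_\mu(u)$. Since $J_1+J_2$ commutes with $x_1$, we get
\begin{equation*}
\mu uB_\mu(u)=-[J_1+J_2,B_\mu(u)].
\end{equation*}
Comparing the highest powers of $u$, we see that $B_\mu(u)=0$ for $\mu\neq0$. So $B(u)$ commutes with $x_1$. By Lemma \ref{L:exp} it commutes with $x_1+x_2$, and hence with $x_2$.
\end{proof}

The next proposition shows that the eigenspace decomposition of $x$ lifts to any solution which degenerates to the given one.

\begin{proposition}\label{P:lift}
Let $R(u)$ be a solvable solution. Suppose that $\lambda$ is a cocharacter of $G$ for which the limit
\begin{equation*}
R^0(u)=\lim_{t\to0}\lambda(t)\cdot R(u)=1-cu^{-k}+\cdots
\end{equation*}
exists and has a closed orbit, and let $x$ be a first leg of $c$. Then some element of $G\cdot R$ commutes with both $x_1$ and $x_2$.
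\end{proposition}
\begin{proof}
Write $x=(1\ot\phi)c$. By Proposition \ref{P:closed}, $x$ is diagonalizable and $R^0(u)$ commutes with $x_1$ and $x_2$. Since $\lambda$ fixes $R^0(u)$, the same proposition shows that $x$ has $\lambda$-degree zero. The adjoint action of $x$ on the separate tensor factors thus decomposes each $\lambda$-homogeneous component of $(\End V)^{\ot2}$ and $(\End V)^{\ot3}$ into simultaneous eigenspaces. We refer to the corresponding pairs and triples of eigenvalues as \emph{weights}.

We have a finite sum $R(u)=\sum_{n\geq0}R^{[n]}(u)$ with $R^{[0]}(u)=R^0(u)$. Let $n\geq1$, and assume that $R^{[m]}(u)$ has weight $(0,0)$ for all $m<n$. We will conjugate $R(u)$, without changing these components, so that $R^{[n]}(u)$ also has weight $(0,0)$. The proposition then follows by induction on $n$.

Let $D^{\alpha,\beta}(u)$ be the component of $R^{[n]}(u)$ of weight $(\alpha,\beta)$. It is a series without constant term. In the part of \eqref{QYBE} of $\lambda$-degree $n$, every term of nonzero weight is a product of one factor $D^{\alpha,\beta}$ and two factors $R^0$.

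\smallskip
\noindent\textit{Step 1}: If $\alpha\neq0$ and $\beta\neq0$, then $D^{\alpha,\beta}(u)=0$.

The component of \eqref{QYBE} of degree $n$ and weight $(\alpha,\beta,0)$ says that $D^{\alpha,\beta}(u)$ is an intertwiner for $R^0(u)$. By Proposition \ref{P:closed} it commutes with $x_1$, and so it is zero.

\smallskip
\noindent\textit{Step 2}: For each $\alpha\neq0$ there is $y^\alpha\in\Lie G$ of degree $n$ such that
\begin{equation}\label{cobound}
D^{\alpha,0}(u)+D^{0,\alpha}(u)=[y^\alpha_1+y^\alpha_2,R^0(u)].
\end{equation}

Set $D(u)=D^{\alpha,0}(u)=\sum_{i\geq1}D^{(i)}u^{-i}$ and $D'(u)=D^{0,\alpha}(u)$. The components of \eqref{QYBE} of degree $n$ and weights $(\alpha,0,0)$ and $(0,\alpha,0)$ are
\begin{align*}
D_{12}R^0_{13}R^0_{23}+R^0_{12}D_{13}R^0_{23}&=R^0_{23}R^0_{13}D_{12}+R^0_{23}D_{13}R^0_{12},\\
D'_{12}R^0_{13}R^0_{23}+R^0_{12}R^0_{13}D_{23}&=R^0_{23}R^0_{13}D'_{12}+D_{23}R^0_{13}R^0_{12},
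\end{align*}
with the same arguments as in \eqref{QYBE}. Modulo $v^{-k-1}$, they reduce to
\begin{align}
[c_{13}+c_{23},D_{12}(u)]\,v^{-k}&\equiv[D_{13}(u+v),R^0_{12}(u)],\label{lin1}\\
[c_{13}+c_{23},D'_{12}(u)]\,v^{-k}&\equiv[D_{23}(v),R^0_{12}(u)].\label{lin2}
\end{align}
The coefficients of $v^{-1},\ldots,v^{-k+1}$ in \eqref{lin1} show, one after the other, that $[D^{(i)}_{13},R^0_{12}(u)]=0$ for $i<k$. The coefficient of $v^{-k}$ on the right-hand side of \eqref{lin1} is therefore $[D^{(k)}_{13},R^0_{12}(u)]$. Set $y=(1\ot\phi)D^{(k)}\in\Lie G$. Taking the coefficient of $v^{-k}$ in \eqref{lin1} and \eqref{lin2} and applying $\phi$ to the third tensor factor, we arrive at
\begin{equation*}
\alpha D(u)=[y_1,R^0(u)]\quad\text{ and }\quad\alpha D'(u)=[y_2,R^0(u)].
\end{equation*}
The left-hand sides have degree $n$ and $R^0(u)$ has degree zero, so \eqref{cobound} holds with $y^\alpha=\alpha^{-1}y^{[n]}$.

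\smallskip
To finish, we act on $R(u)$ by $\exp(-\sum_{\alpha\neq0}y^\alpha)\in G$. This does not affect the components of degree less than $n$. By Steps 1 and 2, it replaces $R^{[n]}(u)$ with $D^{0,0}(u)$.
\end{proof}

\subsection{The analogue of Lie's theorem}

\begin{theorem}\label{T:Lie}
Every completely reducible solvable solution is diagonal.
\end{theorem}
\begin{proof}
Let $R(u)$ be such a solution, and choose the $V_a$ to be irreducible $A(R)$-modules. We must show that they are one-dimensional. Divide each block $R^{ab}(u)$ by the scalar series $\tr R^{ab}(u)/\dim(V_a\ot V_b)$. This changes neither $[r_{12},r_{13}]$ nor the irreducibility of the $V_a$. We may thus assume that every block of $R(u)-1$ is traceless.

By Part \eqref{G:1} of Theorem \ref{T:GIT}, there is a limit $R^0(u)=\lim_{t\to0}\lambda(t)\cdot R(u)$ with a closed orbit. Suppose that $R^0(u)\neq1$, and write $R^0(u)=1-cu^{-k}+\cdots$ with $c\neq0$. The blocks of $c$ are traceless, so they are not all scalar. Hence some leg $x$ of $c$ is non-scalar on some $V_a$. After replacing $R(u)$ with $R_{21}(u)$ if necessary, we may take $x$ to be a first leg. By Proposition \ref{P:lift}, $x$ commutes with $gA(R)g^{-1}$ for some $g\in G$. This algebra acts irreducibly on $V_a$, and we have a contradiction with Schur's lemma.

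Therefore $R^0(u)=1$, and Proposition \ref{P:null} shows that $R(u)=1$. The irreducible modules $V_a$ are then one-dimensional.
\end{proof}

\section{The classification}\label{Sec:class}

\subsection{Completely reducible solutions}
Combining the two preceding sections, we obtain the following result.

\begin{theorem}\label{T:cr}
Let $R(u)$ be a completely reducible solution, and let $V=\bigoplus_aV_a$ be a decomposition into irreducible $A(R)$-modules. Then there exist a semisimple Lie algebra $\mfg\subset\End V$ with a non-degenerate invariant form, and a representation $\rho$ of $Y(\mfg)$ on $V$ extending its inclusion, such that each $V_a$ is an irreducible $Y(\mfg)$-submodule and
\begin{equation}\label{normal}
R(u)=\bigoplus_{a,b}f_{ab}(u)\,R_\rho(u)|_{V_a\ot V_b}
\end{equation}
for some $f_{ab}(u)\in1+u^{-1}\C[\![u^{-1}]\!]$.
\end{theorem}
\begin{proof}
Write $R(u)=R_\rho(u)C(u)$ as in Theorem \ref{T:Levi}. The algebra $A(R)$ is semisimple, and it is generated by its commuting subalgebras $\rho(Y(\mfg))$ and $A(C)$. The radical of $A(C)$ generates a nilpotent ideal of $A(R)$, and so it is zero. Hence $C(u)$ is completely reducible, and by Theorem \ref{T:Lie} the algebra $A(C)$ is commutative. It is therefore central in $A(R)$ and acts by scalars on each $V_a$. This implies that each $V_a$ is irreducible over $Y(\mfg)$, and that each block of $C(u)$ is a scalar series.
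\end{proof}

\begin{corollary}\label{C:deg}
For any solution $R(u)$, the closure of $GL(V)\cdot R$ contains a solution of the form \eqref{normal}. In particular, for every $n$ the transfer matrices $\tr_0\left(R_{01}(u_1)\cdots R_{0n}(u_n)\right)$ of these two solutions have the same characteristic polynomial.
\end{corollary}
\begin{proof}
Suppose that $R(u)$ is not completely reducible. Choose a composition series of the $A(R)$-module $V$, and a cocharacter $\lambda$ whose subspaces $\bigoplus_{m\geq n}V^{[m]}$ are the terms of this series. The limit $R'(u)=\lim_{t\to0}\lambda(t)\cdot R(u)$ exists, and its legs lie in the image of $A(R)$ in $\End(\gr V)$. The radical of $A(R)$ is nonzero and acts as zero on $\gr V$, so $\dim A(R')<\dim A(R)$. After finitely many steps we reach a completely reducible solution, to which Theorem \ref{T:cr} applies. The last assertion holds because invariant polynomial functions are constant on orbit closures.
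\end{proof}

\subsection{Irreducible solutions}
We now come to the main theorem of this paper.

\begin{theorem}\label{T:main}
Let $m\geq0$. For $1\leq i\leq m$, let $\mfg_i$ be a simple Lie algebra with a non-degenerate invariant form, and let $\rho_i$ be a non-trivial finite-dimensional irreducible representation of $Y(\mfg_i)$.
\begin{enumerate}
\item\label{M:1} The tensor product $R_{\rho_1}(u)\ot\cdots\ot R_{\rho_m}(u)$ is an irreducible solution.
\item\label{M:2} Every irreducible solution is equivalent to one of this form.
\item\label{M:3} Two solutions of this form are equivalent if and only if their data agree up to a permutation of the factors, isometric isomorphisms of the $\mfg_i$, isomorphisms of the representations, and shifts $\rho_i\mapsto\rho_i\circ\tau_{s_i}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Set $\mfg=\bigoplus_i\mfg_i$. The finite-dimensional irreducible representations of $Y(\mfg)$ are the outer tensor products $\rho=\rho_1\ot\cdots\ot\rho_m$ of irreducible representations. Such a product is injective on $\mfg$ exactly when each factor is non-trivial, and $R_\rho(u)$ is the tensor product of the $R_{\rho_i}(u)$. Part \eqref{M:1} therefore follows from Lemma \ref{L:legs}, and Part \eqref{M:2} is the case of Theorem \ref{T:cr} with a single summand.

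Consider Part \eqref{M:3}. The stated condition is sufficient by Part \eqref{Y:4} of Theorem \ref{T:Y}. Conversely, suppose that $\rho$ and $\rho'$ act on the same space and that $R_\rho(u)=f(u)R_{\rho'}(u)$. We identify $\mfg$ and $\mfg'$ with their images. By \eqref{R-exp}, $\Omega-\Omega'$ is a scalar, and it is zero because both tensors are traceless. Taking legs, we find that $\mfg=\mfg'$ and that the two forms coincide.

Subtracting the relations \eqref{inter} for $\rho$ and $\rho'$, with $a=J(X)$, shows that
\begin{equation*}
\theta(X)=\rho'(J(X))-\rho(J(X))
\end{equation*}
belongs to $\mfs=\mfs(R_\rho)$. The Lie algebra $\mfs$ contains $\mfg$, and normalizes it because it fixes $\Omega$. So $\mfs/\mfg$ is a trivial $\mfg$-module, and the $\mfg$-module map $\theta:\mfg\to\mfs$ takes values in $\mfg$. By Schur's lemma it acts on each $\mfg_i$ by a scalar $s_i$. This means that $\rho'=\rho\circ(\tau_{s_1}\ot\cdots\ot\tau_{s_m})$.
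\end{proof}

Call an irreducible solution \emph{prime} if $\dim V>1$ and it is not equivalent to a tensor product of two solutions on smaller spaces. The factors of an irreducible tensor product are irreducible. By Theorem \ref{T:main}, the prime solutions are therefore those with $m=1$, and every irreducible solution factors into prime ones in a unique way.

\begin{remark}\label{R:poly}
Multiplying $\Omega$ by $\hbar\in\C^\times$ has the effect of replacing $u$ with $u/\hbar$. By \cite{Dr2}, the finite-dimensional irreducible representations of $Y(\mfg)$ correspond to tuples of monic polynomials indexed by the nodes of the Dynkin diagram. The equivalence classes of prime solutions are thus parametrized by a connected Dynkin diagram, a number $\hbar\in\C^\times$, and a tuple of monic polynomials which are not all equal to $1$. The tuple is taken up to a simultaneous shift of the variable and up to diagram automorphisms.
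\end{remark}

\begin{corollary}\label{C:RTT}
Let $R(u)$ be an irreducible solution.
\begin{enumerate}
\item The series $R(u)$ is a scalar series times the expansion of a rational function, and $R(u)R_{21}(-u)$ is scalar.
\item Suppose that $R(u)$ is prime. Then the algebra generated by the entries of the coefficients of a matrix series $T(u)=1+O(u^{-1})$, subject to the relation
\begin{equation*}
R(u-v)T_1(u)T_2(v)=T_2(v)T_1(u)R(u-v),
\end{equation*}
is isomorphic to $\C[y_1,y_2,\ldots]\ot Y(\mfg)$ for a simple Lie algebra $\mfg$.
\end{enumerate}
\end{corollary}
\begin{proof}
The first part follows from Theorem \ref{T:main} and Part \eqref{Y:4} of Theorem \ref{T:Y}. For the second, Theorem \ref{T:main} allows us to assume that $R(u)=R_\rho(u)$, where $\rho$ is a non-trivial irreducible representation of $Y(\mfg)$ and $\mfg$ is simple. The assertion is then \cite[Theorems 6.2 and 7.3]{W}.
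\end{proof}

\section{Other values at infinity}\label{Sec:twist}

In this last section we consider series $R(u)=R^\infty+O(u^{-1})$ which satisfy \eqref{QYBE} but need not have $R^\infty=1$. Irreducibility is defined as before. Let $\sigma$ be the permutation operator on $V\ot V$. Then $S=\sigma R^\infty$ satisfies the braid relation. Following \cite{Gu}, we call $S$ an \emph{even symmetry} if the following three conditions hold:
\begin{itemize}
\item $S^2=1$, so that $S$ defines an action of the symmetric group on each $V^{\ot n}$;
\item the transpose of $R^\infty$ in the first tensor factor is invertible;
\item the antisymmetrizer acts as zero on $V^{\ot n}$ for some $n$.
\end{itemize}

Examples are obtained by twisting. Let $R'(u)=1+O(u^{-1})$ be a solution on $V'$, and let $\Gamma$ be an affine algebraic group which acts on $V'$ and commutes with $R'(u)$. The coefficients of $\sigma R'(u)$ are then morphisms in $\Rep\Gamma$, and \eqref{QYBE} can be written as a family of identities between such morphisms. Let $\Phi$ be an exact faithful linear monoidal functor from $\Rep\Gamma$ to vector spaces, not necessarily symmetric. The formula
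\begin{equation*}
\sigma R(u)=\Phi(\sigma R'(u))
\end{equation*}
defines a series on $V=\Phi(V')$ which satisfies \eqref{QYBE}, and $S=\Phi(\sigma)$ is an even symmetry. We call $R(u)$ a \emph{twist} of $R'(u)$. Constant Drinfeld twists of Yangian $R$-matrices, such as those studied in \cite{SK}, are of this kind.

\begin{theorem}\label{T:twist}
Let $R(u)=R^\infty+O(u^{-1})$ be an irreducible series satisfying \eqref{QYBE}, and suppose that $S=\sigma R^\infty$ is an even symmetry. Then $R(u)$ is a twist of a solution of the form \eqref{normal}.
\end{theorem}
\begin{proof}
\textit{Step 1}: The coefficients of $\sigma R(u)$ are morphisms in a symmetric tensor category generated by $V$.

By the first two conditions on $S$, there is a cotriangular Hopf algebra $(H,\beta)$ which coacts on $V$ and induces the symmetry $S$ on $V\ot V$ \cite{Ly,Sch}. We may assume that every finite-dimensional comodule is obtained from $V$ by taking direct sums, tensor products, duals and subquotients. The radical of the form $\beta$ is a Hopf ideal, and after dividing by it we may also assume that $\beta$ is non-degenerate. Let $\mathcal C$ be the category of finite-dimensional $H$-comodules, and write $S_{W,U}:W\ot U\to U\ot W$ for its symmetry.

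The functionals $\beta(\cdot,h)$ separate the elements of $H$. A linear endomorphism $f$ of a comodule $W$ is therefore a morphism if and only if
\begin{equation*}
S_{W,U}(f\ot1)=(1\ot f)S_{W,U}\quad\text{ for all }U\in\mathcal C.
\end{equation*}
The class of $U$ for which this holds is closed under direct sums, tensor products, duals and subquotients, so it suffices to check it for $U=V$. When $W=V\ot V$, the condition then says that $f_{12}$ commutes with $R^\infty_{13}R^\infty_{23}$. For the coefficients of $\sigma R(u)$, this is the coefficient of $v^0$ in \eqref{QYBE}.

\smallskip
\noindent\textit{Step 2}: The series $R(u)$ is a twist of a solution $R'(u)=1+O(u^{-1})$.

The objects of $\mathcal C$ with a vanishing exterior power form a class which is closed under the same four operations. It contains $V$, and hence all objects. By Deligne's theorem \cite[Th\'eor\`eme 7.1 and Corollaire 6.20]{De}, a rigid abelian symmetric tensor category over $\C$ with $\End(\mathbf 1)=\C$, which has this property and admits a tensor generator, is equivalent to $\Rep\Gamma$ for an affine algebraic group $\Gamma$. Let $V'\in\Rep\Gamma$ correspond to $V$, and let $\sigma R'(u)$ correspond to $\sigma R(u)$. As $S$ corresponds to $\sigma$, the series $R'(u)$ is a solution with constant term $1$. Its twist by the forgetful functor $\Phi$ of $\mathcal C$ is $R(u)$.

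\smallskip
\noindent\textit{Step 3}: The solution $R'(u)$ is completely reducible.

The group $\Gamma$ normalizes $A(R')$, so it preserves the socle $U'\neq0$ of the $A(R')$-module $V'$. The coefficients of $\sigma R'(u)$ map $U'\ot V'$ into $V'\ot U'$, and $V'\ot U'$ into $U'\ot V'$. Applying $\Phi$, we see that $R(u)$ preserves $\Phi(U')\ot V$ and $V\ot\Phi(U')$. By irreducibility $\Phi(U')=V$, and hence $U'=V'$. Theorem \ref{T:cr} now applies to $R'(u)$.
\end{proof}

\begin{remark}
The third condition in the definition of an even symmetry cannot be omitted from Theorem \ref{T:twist}. If $S$ is the graded permutation operator of a superspace with nonzero odd part, then $\sigma R(u)=S-u^{-1}$ defines an irreducible series satisfying \eqref{QYBE}. It is not a twist in the above sense, because no antisymmetrizer of $S$ vanishes.
\end{remark}

\end{document}
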